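\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\Cov}{\mathbf{Cov}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\vol}{vol}
\allowdisplaybreaks

\title{Testing Convex Truncation of an Unknown Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of deciding whether $n$-dimensional normal data has been truncated to an unknown convex set, when the mean and covariance of the normal distribution are also unknown. Our main results are the following.
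\begin{enumerate}
\item There is a $\mathrm{poly}(n/\eps)$-time algorithm that distinguishes all Gaussians from all convex truncations of Gaussians that discard at least $\eps$ of the mass. It makes no assumption on the Gaussian, the set, or the mass that survives.
\item If a constant fraction of the mass survives, then $O(n^2/\eps^2)$ samples suffice, and this is optimal up to logarithmic factors.
\end{enumerate}
De, Nadimpalli and Servedio solved the case of a known Gaussian using the first two moments, which carry no information once the parameters are unknown. For unknown parameters, the known learning algorithms for general convex sets use about $n^{\sqrt n}$ samples.

Our algorithm rests on a geometric theorem: there is an absolute constant $k$ such that, in every dimension, no convex truncation of a Gaussian has the same first $k$ moments as a Gaussian. The same holds for the uniform distribution on any convex body, and in both cases the discrepancy is at least inverse polynomial.
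\end{abstract}

\section{Introduction}

A sample is \emph{truncated} if the points that fell outside some set were never recorded. Estimation from truncated normal data is a classical subject, and it has recently been given an algorithmic theory in high dimensions \cite{DGTZ18,KTZ19,LMZ24}. Before correcting for truncation, one would like to know whether any has occurred. De, Nadimpalli and Servedio \cite{DNS23} showed that this can be far easier than learning. With $O(n/\eps^2)$ samples, they distinguish $N(0,I_n)$ from its restriction to any convex set of volume at most $1-\eps$.

Their tester must be told the mean and covariance of the untruncated population. In the estimation problems that motivate the subject, these are exactly the quantities one does not know, and the only data available for estimating them is the data under suspicion. The difficulty is a real one. The tester of \cite{DNS23} looks for a shifted mean or a reduced second moment, and some other Gaussian explains both perfectly. With unknown parameters, the tester has to find evidence that the data is not Gaussian at all.

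It is not clear that a small sample contains such evidence. Convex sets form an infinite-dimensional class, most low-dimensional marginals of a convex body are nearly Gaussian, and a non-Gaussian log-concave distribution can match any prescribed number of Gaussian moments. We show that convex truncation nevertheless always leaves a trace in the moments of bounded degree.

\subsection{Our Results}

A \emph{convex truncation} is a distribution $N(\mu,\Sigma)|_K$, where $\Sigma\succ0$ and $K\subseteq\R^n$ is convex with nonempty interior. Its \emph{mass} is the probability of $K$ under $N(\mu,\Sigma)$. We also admit the uniform distribution on a convex body, which is the limiting case $\Sigma\to\infty$, and assign it mass $0$.

An \emph{$\eps$-tester} receives independent samples and succeeds with probability at least $9/10$ at the following task. It must output ``un-truncated'' on every nondegenerate Gaussian, and ``truncated'' on every convex truncation of mass at most $1-\eps$. It is not given $\mu$, $\Sigma$ or $K$. Throughout, $n\ge2$, and time is measured in arithmetic operations.

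\subsubsection{Efficient Algorithms}

\begin{theorem}[Arbitrary convex truncations]\label{thm:main}
There is an $\eps$-tester that uses $O(n^2/\eps^2)+n^{O(1)}$ samples and runs in time $O(n^4/\eps^2)+n^{O(1)}$. All the implied constants are absolute.
\end{theorem}

To our knowledge, no polynomial sample bound was known for this problem, even with unlimited computation and constant mass. Theorem~\ref{thm:main} needs no lower bound on the mass. Its main ingredient is the following statement. (A random vector is \emph{isotropic} if it has mean $0$ and covariance $I_n$.)

\begin{theorem}[Boundedly many moments suffice]\label{thm:moments}
There are absolute constants $k$ and $c>0$ with the following property. If $X$ is an isotropic affine image of a convex truncation of mass at most $1-\eps$, then some monomial $p$ of degree at most $k$ satisfies
\[
\Big|\E[p(X)]-\E_{G\sim N(0,I_n)}[p(G)]\Big|\ \ge\ (c\eps/n)^k .
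\]
\end{theorem}

In particular, $k$ moments tell every convex body, in every dimension, from every Gaussian. The constant $k$ that we obtain is very large. Under the usual assumption of truncated statistics, that a constant fraction of the mass survives, we can determine the sample complexity.

\begin{theorem}[Mass bounded below]\label{thm:mass}
Fix $\alpha>0$, and suppose that truncations are promised to have mass at least $\alpha$. Then there is an $\eps$-tester that uses $O_\alpha(n^2/\eps^2)$ samples. If $\alpha$ exceeds an absolute constant $\alpha_0<1$, the tester uses only skewness and kurtosis, and runs in time $O(n^4/\eps^2)$.
\end{theorem}

We do not know whether $O(n^2/\eps^2)$ samples suffice without the promise, or whether they suffice for a polynomial-time tester when $\alpha\le\alpha_0$.

\subsubsection{An Information-Theoretic Lower Bound}

Theorem~\ref{thm:mass} is optimal up to logarithmic factors in both $n$ and $\eps$. A single unknown scale parameter already raises the complexity from the $\Theta(n)$ of \cite{DNS23} to $\wt\Theta(n^2)$.

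\begin{theorem}[Lower bound]\label{thm:lb}
Let $n$ be sufficiently large and $2^{-n^{1/10}}\le\eps\le1/10$. There is an $s>0$ such that $\Omega\big(n^2/(\eps^2\log^4(n/\eps))\big)$ samples are needed to distinguish $N(0,s^2I_n)$ from the distributions $N(0,I_n)|_K$ with $K$ symmetric, convex, and of mass in $[1-3\eps,1-\eps]$.
\end{theorem}

\subsection{Techniques}

\noindent\textbf{Upper Bounds.} In isotropic position, a convex truncation has density proportional to $\exp(-\frac12x^TBx-b\cdot x)$ on a convex set. We measure the truncation by $a=\tr(I-B)$, which plays the role of the total convex influence in \cite{DNS23}. The algorithm cannot estimate $a$. The proof of Theorem~\ref{thm:moments} shows that $a$ must vanish if the low-degree moments are Gaussian. It has three steps.

First, suppose that the skewness and kurtosis look Gaussian. By solving a Neumann problem on the set, we construct a vector field that violates Stein's identity by $a/2$ and has energy $O(a)$. This step uses the fact that the density is exactly log-quadratic up to a hard boundary.

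Second, such a field forces the optimal denoiser of $X$, under Gaussian noise, to be nonlinear. Roughly, it beats the best linear denoiser by $\Omega(a)$ at a constant signal-to-noise ratio $t$.

Third, we show that Gaussian low-degree moments rule this out. Let $J(t)$ measure the advantage of the optimal denoiser. Matching moments make $J$ vanish to high order at $t=0$, but Taylor expansion says nothing beyond $t=1/\mathrm{poly}(n)$. To go further we track the growth exponent $\rho=tJ'/J$. Bochner's formula shows that $\rho$ can drop quickly only if the posterior covariance has many large eigenvalues. The weight of these eigenvalues grows with a bounded exponent, so it cannot catch up with $J'$ while $\rho$ is large. A large exponent therefore persists up to constant $t$, where it forces $J\ll a$. This step uses only log-concavity.

\medskip\noindent\textbf{Lower Bound.} We intersect polynomially many random slabs. To a small sample, this looks like a radial reweighting of the Gaussian. Changing the variance cancels the first-order term of the reweighting, and the remainder has size $\wt O(\eps/n)$.

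\subsection{Related Work}

Truncation detection has also been studied for polynomial threshold functions \cite{DLNS24} and juntas \cite{HN23}, in both cases with a known background distribution. Lee, Mehrotra and Zampetakis \cite{LMZ26} allow an unknown background distribution, given untruncated samples from it. We have no such samples. The paper \cite{CGWY25} tests the mean of a Gaussian in the presence of truncation.

With unknown parameters and an unknown set, earlier work concerns learning, and it assumes a lower bound on the mass. The algorithms of \cite{KTZ19,LMZ24} have the Gaussian surface area in the exponent, which gives $n^{O(\sqrt n)}$ for convex sets at constant mass and accuracy. Polynomial time is known for halfspaces and boxes \cite{LMZ24,LSSW26}. V\'ari-Kakas and Wiedmer \cite{VW26} recently extended this to sets whose boundary lies in the zero set of a polynomial of degree $d$, using moments of degree $O(d)$. A general convex set has no such polynomial. The skewness and kurtosis statistics that we use go back to \cite{Mar70,MRS94}.

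Our proofs borrow several ideas from convex geometry. Applying Bochner's formula to a Poisson equation is the method of \cite{CFM04,Kla09}. The denoising process is Eldan's stochastic localization \cite{Eld13}. Inequality \eqref{eq:Gamma} below adapts the log-convexity argument of Klartag and Putterman \cite{KP23}, and \eqref{eq:Psi} is an eigenvalue estimate of the kind used in \cite{KL22,Gua24}. What is new is the construction in Proposition~\ref{prop:field}, and the coupling of these two inequalities in Proposition~\ref{prop:freq}. We do not need the recent resolution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL26}). The lower bound uses random polytopes as in \cite{Naz03}, and follows Eldan's strategy \cite{Eld11} of comparing radial profiles.

\section{Preliminaries}

\subsection{Basic Notation and Background}

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product. The letters $c,C$ denote positive absolute constants, and subscripts such as $C_p$ indicate dependence on a parameter. Let $\gamma=N(0,I)$, let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $U(\alpha)=\varphi(\Phi^{-1}(\alpha))$. We have $U(\alpha)\ge c\alpha(1-\alpha)$, and $U(\alpha)/(1-\alpha)\to\infty$ as $\alpha\to1$. The Gaussian isoperimetric inequality \cite{Bor75} says that a set of measure $\alpha$ has Gaussian surface area at least $U(\alpha)$.

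\begin{fact}[Brascamp--Lieb \cite{BL76}]\label{fact:BL}
If $X$ has density $e^{-V}$ on a convex set, and $V(x)-\frac12x^TQx$ is convex for some $Q\succ0$, then $\Var[g(X)]\le\E[\nabla g^TQ^{-1}\nabla g]$ for all smooth $g$.
\end{fact}

\begin{fact}[Bochner--Reilly; see \cite{KM17}]\label{fact:bochner}
Let $X$ have a smooth density $e^{-V}$ on a smooth convex body, and let $L=\Delta-\nabla V\cdot\nabla$. If $u$ is smooth with vanishing normal derivative, then
\[
\E[(Lu)^2]\ge\E\|\nabla^2u\|^2+\E[\nabla u^T\,\nabla^2V\,\nabla u].
\]
On $\R^n$ this holds with equality, provided $\nabla^2V$ and the derivatives of $u$ are bounded.
\end{fact}

\begin{fact}[Reverse H\"older; see \cite{CW01}]\label{fact:holder}
If $X$ is log-concave and $p$ is a polynomial of degree $d$, then $(\E|p(X)|^q)^{1/q}\le C_{d,q}\E|p(X)|$. If $X$ is also isotropic, then $\E e^{2\theta\cdot X}\le2$ whenever $|\theta|\le c$.
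\end{fact}

\paragraph{Whitening.} Our algorithms begin by \emph{whitening to accuracy $\eta\le1/2$}. They draw $Cn^2/\eta^2$ samples, find an affine map that makes these samples isotropic, and apply the map to all later samples. For an isotropic log-concave distribution and $N$ samples, Fact~\ref{fact:holder} bounds the mean squared Frobenius error of the empirical mean and covariance by $O(n^2/N)$. So with probability $0.99$, the later samples are distributed as
\begin{equation}\label{eq:white}
\wt X=SX+m,\qquad S\succ0,\quad \|S^2-I\|\le\eta,\quad |m|\le\eta,
\end{equation}
where $X$ is an isotropic affine image of the input distribution.

\subsection{The Distributions We Consider}\label{sec:form}

Let $X$ be an isotropic affine image of a convex truncation of mass $\alpha<1$. Its density is proportional to
\[
\exp\big(-\tfrac12x^TBx-b\cdot x\big)\mathbf 1_K(x),
\]
where $B\succeq0$ and $K\ne\R^n$ is convex. We say that $X$ is in \emph{standard form}. Let $\beta$ be the least eigenvalue of $B$, let $r$ be the distance from $0$ to $\partial K$, and put
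\[
a=\tr(I-B),\qquad v=\E\big[|X|^2X\big],\qquad R=\E\big[(|X|^2-n)XX^T\big]-2I .
\]
The skewness vector $v$ and the kurtosis matrix $R$ vanish for $\gamma$.

\begin{lemma}\label{lem:basic}
We have $\alpha^2/2\le\beta$, $B\preceq I$, $r\ge c$, and $|b|\le a/r$. If $\alpha>0$ then $a\ge r\sqrt\beta\,U(\alpha)/\alpha$. In all cases $a\ge2c_1(1-\alpha)$ for an absolute constant $c_1\in(0,1/2)$.
\end{lemma}

\begin{proof}
Fact~\ref{fact:BL} gives $B\preceq I$. Suppose $\alpha>0$. The map $B^{1/2}$ turns the underlying Gaussian into a translate of $\gamma$, and $B^{1/2}X$ has covariance $B$. Its one-dimensional marginals have density at most $1/(\alpha\sqrt{2\pi})$, and hence variance at least $\alpha^2/2$.

There is a unit vector $\theta$ with $\theta\cdot X\le r$ almost surely. Since $\theta\cdot X$ is centered, $2r\ge\E|\theta\cdot X|\ge c$ by Fact~\ref{fact:holder}.

Let $\nu$ be the outer normal of $K$, and let $\sigma$ be surface measure on $\partial K$ weighted by the density of $X$. The divergence theorem gives $\int\nu\,d\sigma=-b$ and $\int x\cdot\nu\,d\sigma=n-\tr B=a$. By convexity $x\cdot\nu\ge r$, so $|b|\le\sigma(\partial K)\le a/r$. The image of the unit ball under $B^{1/2}$ contains the ball of radius $\sqrt\beta$, so isoperimetry gives $\sigma(\partial K)\ge\sqrt\beta\,U(\alpha)/\alpha$. The last claim follows if $\beta\ge1/2$, and otherwise $a\ge1/2$.
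\end{proof}

We call $X$ \emph{regular} if $K$ is bounded with smooth boundary. Any $K$ can be exhausted from inside by such bodies. Along this exhaustion, after restoring isotropy, $B$, $a$, $\alpha$ and all moments converge to those of $X$.

\subsection{Stochastic Localization}

Let $X$ be regular, let $W_t$ be an independent Brownian motion in $\R^n$, and let $\theta_t=tX+W_t$. The conditional law of $X$ given $(\theta_s)_{s\le t}$ is the law of $X$ reweighted by $\exp(\theta_t\cdot x-t|x|^2/2)$. We write $\E_t,\Var_t,\Cov_t$ for this posterior, and $m_t,A_t,\kappa_t$ for its mean, covariance and third central moment tensor. They are the first three $\theta$-derivatives, at $\theta_t$, of $\log Z$, where
\[
Z(t,\theta)=\E\exp(\theta\cdot X-t|X|^2/2).
\]
Fact~\ref{fact:BL} applies to the posterior with $Q=B+tI$. The standard equations \cite{Eld13,KL22} state that, for a Brownian motion $\wt W$ and any bounded function $g$,
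\[
d\theta_t=m_t\,dt+d\wt W_t,\qquad d\,\E_t[g]=\Cov_t(g,x)\cdot d\wt W_t,\qquad dA_t=\kappa_t\,d\wt W_t-A_t^2\,dt .
\]
The following two processes would vanish if $X$ were Gaussian:
\[
M_t=(1+t)m_t-\theta_t,\qquad H_t=A_t-\frac{I}{1+t}.
\]
They satisfy $M_0=0$ and $dM_t=(1+t)H_t\,d\wt W_t$. With $f(\lambda)=\max(\lambda-2,0)^3$, define
\[
J(t)=\E|M_t|^2,\qquad \calE(t)=\frac{J(t)}{(1+t)^2},\qquad \Gamma(t)=\E\|H_t\|^2,\qquad \Psi(t)=\E\tr f(A_t).
\]
The linear estimator $\theta_t/(1+t)$ of $X$ has mean squared error $n/(1+t)$, and $\calE$ is its excess over the optimal error $\E\tr A_t$. Thus
\begin{equation}\label{eq:J}
J'=(1+t)^2\Gamma,\qquad \E\tr H_t=-\calE .
\end{equation}
The posterior mean is a bounded function of $\theta_t$, so its Jacobian is not identically $I/(1+t)$. Hence $\Gamma,J>0$ for $t>0$.

Let $\lambda$ be an eigenvalue of $A_t$ and $h=\lambda-1/(1+t)$. Separating the cases $\lambda\le4$ and $\lambda>4$ gives $h^3\le\lambda h^2\le4h^2+8f(\lambda)$. If $\lambda>2$ then $h\ge1$, and so $\lambda^3\le64h^2+8f(\lambda)$. Summing over eigenvalues,
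\begin{equation}\label{eq:spec}
\E\tr H_t^3\le\E\tr(A_tH_t^2)\le4\Gamma+8\Psi,\qquad \E\sum_{\lambda>2}\lambda^3\le64\Gamma+8\Psi .
\end{equation}

We fix $T=400$ from now on, and set
\[
\Lambda=\int_0^T\frac{\Gamma(t)+\Psi(t)}{\sqrt t}\,dt,\qquad P=(B+TI)^{-1},\qquad D=P-\frac I{1+T}=\frac{(I-B)P}{1+T}.
\]
By Fact~\ref{fact:BL},
\begin{equation}\label{eq:D}
H_T\preceq D,\qquad 0\preceq D\preceq I,\qquad \tr D\le\frac a{T(1+T)} .
\end{equation}

\section{A Polynomial-Time Algorithm for Arbitrary Convex Truncations}

In this section we prove Theorem~\ref{thm:moments}. We show that Gaussian-looking moments imply both $a\le C\Lambda$ and $\Lambda\le\delta a$, for $\delta$ as small as we like.

\subsection{Useful Structural Results}

Stein's identity says that $\E[G\cdot F(G)-\dv F(G)]=0$ for $G\sim\gamma$. We first show that a truncation with little skewness and kurtosis must violate it.

\begin{proposition}\label{prop:field}
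There is an absolute constant $c_0>0$ such that the following holds. If $X$ is regular and
\begin{equation}\label{eq:quiet}
|v|\le c_0,\qquad\|R\|\le c_0,\qquad\tr R\ge-a,
\end{equation}
then there is a smooth $F:K\to\R^n$ with
\[
\E[X\cdot F-\dv F]\ge a/2\qquad\text{and}\qquad\E\|\nabla F\|^2+\E[F^TBF]\le5a .
\]
\end{proposition}

\begin{proof}
Let $L=\Delta-(Bx+b)\cdot\nabla$. Let $u$ solve $-Lu=|x|^2-n$ on $K$ with Neumann boundary conditions, and put $F=\nabla u-x$. For every smooth $g$ we have $\E[\nabla u\cdot\nabla g]=\E[(|X|^2-n)g]$. Taking $g$ linear, and then $g=x^TQx/2$ with $Q$ symmetric, gives
\[
\E[F]=v,\qquad \E[F\cdot QX]=\tfrac12\tr(QR).
\]
Since $\E[Lu]=0$, we have $\E[\Delta u]=\E[(BX+b)\cdot\nabla u]$. That is,
\[
\E[\dv F]=-a+\tfrac12\tr(BR)+b\cdot v .
\]
Therefore
\begin{equation}\label{eq:stein}
\E[X\cdot F-\dv F]=a+\tfrac12\tr((I-B)R)-b\cdot v .
\end{equation}
Next, $\E[(Lu)^2]=2n+\tr R$. Substituting $\nabla u=x+F$ in Fact~\ref{fact:bochner} gives
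\[
2n+\tr R\ge n+2\E[\dv F]+\E\|\nabla F\|^2+\tr B+\tr(BR)+\E[F^TBF],
\]
which rearranges to
\begin{equation}\label{eq:energy}
\E\|\nabla F\|^2+\E[F^TBF]\le3a-\tr R+2\tr((I-B)R)-2b\cdot v .
\end{equation}
By Lemma~\ref{lem:basic}, $|\tr((I-B)R)|\le c_0a$ and $|b\cdot v|\le Cc_0a$. For small $c_0$, the two claims follow from \eqref{eq:stein} and \eqref{eq:energy}.
\end{proof}

The violation is still visible through noise of constant size.

\begin{proposition}\label{prop:denoise}
If $X$ is regular and satisfies \eqref{eq:quiet}, then $a\le C\Lambda$ and $\beta a\le CJ(T)$.
\end{proposition}

\begin{proof}
Take $F$ from Proposition~\ref{prop:field}. We have $X-W_T=M_T+(1+T)(X-m_T)$, and $W_T$ is independent of $X$. Hence
\begin{equation}\label{eq:split}
\frac a2\le\E[M_T\cdot F(X)]+\E\Big[(1+T)\sum_i\Cov_T(x_i,F_i)-\E_T[\dv F]\Big].
\end{equation}
By Fact~\ref{fact:BL}, the bilinear form
\[
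\calB(g,h)=\E\big[\E_T[\nabla g^TP\nabla h]-\Cov_T(g,h)\big]
\]
is positive semidefinite. The last term of \eqref{eq:split} equals
\[
\E\langle(I-B)P,\nabla F\rangle-(1+T)\sum_i\calB(x_i,F_i).
\]
We have $\|(I-B)P\|^2\le a/T^2$ and $\sum_i\calB(F_i,F_i)\le5a/T$. By \eqref{eq:J} and \eqref{eq:D},
\[
(1+T)^2\sum_i\calB(x_i,x_i)=(1+T)^2(\tr D+\calE(T))\le2a+J(T).
\]
By Cauchy--Schwarz, the last term of \eqref{eq:split} is therefore at most
\[
\sqrt5\,a/T+\sqrt{5a/T}\,\sqrt{2a+J(T)}\ \le\ a/4+\sqrt{aJ(T)} .
\]
We conclude that
\begin{equation}\label{eq:reduced}
a/4\le\E[M_T\cdot F(X)]+\sqrt{aJ(T)} .
\end{equation}
If $\beta>0$ then $\E|F|^2\le5a/\beta$, and \eqref{eq:reduced} gives $\beta a\le CJ(T)$.

For the other bound, we pair the martingales $M_t$ and $\E_t[F]$:
\[
\E[M_T\cdot F(X)]=\int_0^T(1+t)\,\E\sum_i\Cov_t\big((H_tx)_i,F_i\big)\,dt .
\]
Here $\sum_i\Var_t[(H_tx)_i]=\tr(A_tH_t^2)$, and $\E\sum_i\Var_t[F_i]\le5a/t$ by Fact~\ref{fact:BL}. By \eqref{eq:spec} and Cauchy--Schwarz, the integral is at most
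\[
C\sqrt a\int_0^T\sqrt{(\Gamma+\Psi)/t}\;dt\le C\sqrt{a\Lambda}.
\]
Also $J(T)\le C\Lambda$ by \eqref{eq:J}. Now \eqref{eq:reduced} gives $a\le C\Lambda$.
\end{proof}

\subsection{Low-Degree Moments Control Denoising}

Say that $X$ \emph{matches $k$ moments within $\eta$} if $|\E[p(X)]-\E_\gamma[p]|\le\eta$ for all monomials $p$ of degree at most $k$. Let $\bar a=\min(a,1)$. The goal of this subsection is the following.

\begin{proposition}\label{prop:freq}
For every $\delta>0$ there is a $k=k(\delta)$ such that, if $X$ is regular and matches $k$ moments within $(\bar a/n)^k$, then $\Lambda\le\delta a$.
\end{proposition}

We first treat very small times, where losses polynomial in $n$ are harmless.

\begin{lemma}\label{lem:small}
If $X$ is regular and matches $4p$ moments within $\eta\le1$, then for $0<t\le1/n$,
\[
J(t)+\Gamma(t)+\Psi(t)\le n^{C_p}(\eta+t^p).
\]
\end{lemma}

\begin{proof}
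Regard $M=(1+t)\nabla\log Z-\theta$ and $H=\nabla^2\log Z-I/(1+t)$ as functions of $(t,\theta)$. Consider the region $0\le t\le1/n$, $|\theta|\le c$. There $Z\ge e^{-1/2}$ by Jensen's inequality. By Cauchy--Schwarz and Fact~\ref{fact:holder}, the derivatives of $Z$ of order at most $2p+2$ are bounded by $n^{C_p}$. So the derivatives of $M$ and $H$ of order $2p$ obey a bound of the same form.

The Taylor coefficients of $M$ and $H$ at $(0,0)$ of order less than $2p$ are polynomials in the moments of degree at most $4p$. They vanish when the moments are Gaussian, so they are at most $n^{C_p}\eta$ in absolute value. In the region, $\Xi=|M|+\|H\|$ therefore satisfies
\[
\Xi\le n^{C_p}\big(\eta+(t+|\theta|)^{2p}\big).
\]
Now put $\theta=\theta_t$. We have $\E|\theta_t|^{4p}\le n^{C_p}t^{2p}$, which also bounds $\Pr[|\theta_t|>c]$ by Markov's inequality. Thus $\E[\min(\Xi,1)^2]\le n^{C_p}(\eta^2+t^{2p})$. Jensen's inequality gives $\E[(1+\Xi)^6]\le n^C$. Finally $\tr f(A_t)\le\|H_t\|^3$, so
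\[
J+\Gamma+\Psi\le\E[\Xi^2+\Xi^3]\le\E[\min(\Xi,1)(1+\Xi)^3].
\]
Cauchy--Schwarz finishes the proof.
\end{proof}

For larger times we need dimension-free inequalities. Define
\[
\rho(t)=\frac{tJ'(t)}{J(t)}=\frac{t\,\Gamma(t)}{\calE(t)},\qquad y(t)=\frac{\Psi(t)}{\Gamma(t)} .
\]

\begin{lemma}\label{lem:ode}
If $X$ is regular then, for an absolute constant $C_1$ and all $t>0$,
\begin{align}
t\Psi'&\le C_1(\Gamma+\Psi),\label{eq:Psi}\\
t\,\Gamma'/\Gamma&\ge\rho-1-t(12+16y),\label{eq:Gamma}\\
\rho'/\rho&\ge-(12+16y).\label{eq:rho}
\end{align}
Moreover $\Gamma(T)\le\calE(T)+a$.
\end{lemma}

\begin{proof}
Work in an eigenbasis of $A_t$, with eigenvalues $\lambda_i$. It\^o's formula gives
\[
\Psi'=\frac12\E\sum_{i,j,l}\kappa_{ijl}^2\,\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}-\E\sum_i\lambda_i^2f'(\lambda_i),
\]
where the quotient means $f''(\lambda_i)$ if $\lambda_i=\lambda_j$. The quotient is at most $6\lambda_*\mathbf 1[\lambda_*>2]$, where $\lambda_*=\max(\lambda_i,\lambda_j,\lambda_l)$. Let $N_i$ be the symmetric matrix with entries $\kappa_{ijl}\mathbf 1[\lambda_j,\lambda_l\le\lambda_i]$. By the symmetry of $\kappa$,
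\[
\Psi'\le9\,\E\sum_{i:\,\lambda_i>2}\lambda_i\|N_i\|^2 .
\]
With $z=x-m_t$, Fact~\ref{fact:BL} gives
\[
\|N_i\|^2=\Cov_t(z_i,z^TN_iz)\le\sqrt{\lambda_i}\,\big(4\E_t|N_iz|^2/t\big)^{1/2}\le2\lambda_i\|N_i\|/\sqrt t .
\]
So $\|N_i\|^2\le4\lambda_i^2/t$, and \eqref{eq:Psi} follows from \eqref{eq:spec}.

Next, $dH_t=\kappa_t\,d\wt W_t-\big(H_t^2+2H_t/(1+t)\big)dt$. Using \eqref{eq:spec},
\begin{equation}\label{eq:Gprime}
\Gamma'=\E\|\kappa_t\|^2-2\E\tr H_t^3-\frac{4\Gamma}{1+t}\ \ge\ \E\|\kappa_t\|^2-12\Gamma-16\Psi .
\end{equation}
The density of $\theta_t$ is proportional to $e^{-V}$, where $V=|\theta|^2/(2t)-\log Z(t,\theta)$. Thus $\nabla^2V=I/t-A\preceq I/t$. Let $L=\Delta-\nabla V\cdot\nabla$, and let $e(\theta)=M(t,\theta)/(1+t)$. Then $\E|e|^2=\calE$, $\nabla e=H$ and $\nabla^2e=\kappa$. Integration by parts and the equality case of Fact~\ref{fact:bochner} give
\[
\Gamma^2=\big(\E[e\cdot Le]\big)^2\le\calE\cdot\E|Le|^2\le\calE\big(\E\|\kappa_t\|^2+\Gamma/t\big).
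\]
Hence $t\,\E\|\kappa_t\|^2\ge(\rho-1)\Gamma$, and \eqref{eq:Gprime} yields \eqref{eq:Gamma}. By \eqref{eq:J}, $t\calE'/\calE\le\rho$. Since $t\rho'/\rho=1+t\,\Gamma'/\Gamma-t\calE'/\calE$, we obtain \eqref{eq:rho}.

Finally, by \eqref{eq:D} the eigenvalues of $H_T$ lie in $[-1,1]$, and the positive ones sum to at most $\tr D$. So $\|H_T\|^2\le2\tr D-\tr H_T$. Taking expectations gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:freq}]
We choose constants depending only on $\delta$, in the following order. First choose a large $\rho_0\ge2C_1+2+28T$, and put $\rho_1=e^{28T}\rho_0$. Then choose an integer $p\ge((1+T)^2+C_1)\rho_1+1+C_1$, and then a large integer $\ell\ge4$. Set $k=\ell(p+1)$ and $t_0=(\bar a/n)^\ell$.

Call a time $t$ \emph{steep} if $y(t)\le1$ and $\rho(t)\ge\rho_1$. Let $t_1$ be the first steep time in $[t_0,T]$, and let $t_1=T$ if there is none. We bound the contributions to $\Lambda$ from before and after $t_1$.

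\medskip\noindent\textbf{Before $t_1$.} Lemma~\ref{lem:small}, with $p+1$ in place of $p$ and $\eta=t_0^{p+1}$, gives
\[
J+\Gamma+\Psi\le n^{C_p}t_0^{p+1}\qquad\text{on }(0,t_0].
\]
Let $G=J+t\Psi$. At a time that is not steep we have $t\,\Gamma\le\rho_1G$. Indeed, either $t\,\Gamma<t\Psi$, or $t\,\Gamma=\rho\calE<\rho_1J$. By \eqref{eq:J} and \eqref{eq:Psi}, at such a time
\[
tG'\le\big((1+T)^2+C_1\big)t\,\Gamma+(1+C_1)t\Psi\le pG .
\]
So on $[t_0,t_1)$ we have $G(t)\le G(t_0)(t/t_0)^p\le n^{C_p}t_0t^p$, and hence
\[
\Gamma+\Psi\le(\rho_1+1)G/t\le(\rho_1+1)T^{p-1}n^{C_p}t_0 .
\]
Since $t_0\le an^{-\ell}$ and $n\ge2$, for large $\ell$ the interval $(0,t_1)$ contributes at most $\delta a/2$ to $\Lambda$.

\medskip\noindent\textbf{After $t_1$.} Suppose $t_1<T$, so that $t_1$ is steep. We claim that $y\le1$ and $\rho\ge\rho_0$ throughout $[t_1,T]$. As long as $y\le1$, \eqref{eq:rho} gives $\rho\ge e^{-28T}\rho_1=\rho_0$. At a time when $y=1$ and $\rho\ge\rho_0$, \eqref{eq:Psi} and \eqref{eq:Gamma} give
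\[
ty'=t\Psi'/\Gamma-t\,\Gamma'/\Gamma\le2C_1-(\rho_0-1-28T)<0 .
\]
So $y$ never exceeds $1$, which proves the claim.

At time $T$, the claim and Lemma~\ref{lem:ode} give
\[
\rho_0\calE(T)\le T\,\Gamma(T)\le T\calE(T)+Ta .
\]
Therefore $J(T)\le Ca/\rho_0$. Since $\rho\ge1$, we also have $J(t)\le(t/T)J(T)$ on $[t_1,T]$. Using $\Psi\le\Gamma\le J'$ and integrating by parts,
\[
\int_{t_1}^T\frac{\Gamma+\Psi}{\sqrt t}\,dt\le\frac{2J(T)}{\sqrt T}+\int_{t_1}^T\frac{J(t)}{t^{3/2}}\,dt\le\frac{4J(T)}{\sqrt T}\le\frac{Ca}{\rho_0}.
\]
This is at most $\delta a/2$ when $\rho_0$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments} and the Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $C$ be the constant in Proposition~\ref{prop:denoise}, and let $k\ge k(1/(2C))$ be a large absolute constant. Suppose that a regular $X$ matches $k$ moments within $\eta=(\bar a/n)^k$. Then $|v|$, $\|R\|$ and $|\tr R|$ are all at most $n^2\eta$, so \eqref{eq:quiet} holds. Propositions~\ref{prop:denoise} and~\ref{prop:freq} give $a\le C\Lambda\le a/2$. This is impossible, since $a>0$.

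So for every regular $X$, some moment of degree at most $k$ differs from its Gaussian value by at least $(\bar a/n)^k$. By the approximation in Section~\ref{sec:form}, the same holds for every $X$ in standard form. Lemma~\ref{lem:basic} gives $\bar a\ge c_1\eps$.
\end{proof}

\begin{center}\fbox{\parbox{0.92\textwidth}{
\textbf{Algorithm 1:} \textsc{Moment-Test}$(\calD,\eps)$
\begin{enumerate}
\item Let $\tau=(c_1\eps/n)^k$. Whiten to accuracy $\tau/n^{C_k}$.
\item Using $n^{C_k}/\tau^2$ fresh samples, estimate all moments of degree at most $k$.
\item Output ``truncated'' if some estimate is more than $\tau/2$ from its value under $\gamma$. Otherwise output ``un-truncated.''
\end{enumerate}}}\end{center}

By \eqref{eq:white} and Fact~\ref{fact:holder}, the moments of $\wt X$ are within $\tau/5$ of those of $X$. By Chebyshev's inequality, with probability $0.99$ all estimates are within $\tau/5$ of the moments of $\wt X$. If $\calD$ is Gaussian then $X\sim\gamma$, and otherwise Theorem~\ref{thm:moments} applies. So \textsc{Moment-Test} is an $\eps$-tester with error probability at most $0.02$, and it runs in time $(n/\eps)^{O(1)}$. We improve the dependence on $\eps$ in the next section.

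\section{An $O(n^2/\eps^2)$-Sample Algorithm When the Mass Is Bounded Below}

\subsection{Useful Preliminaries}

Call $X$ \emph{$\eps$-quiet} if $|v|\le c_0/2$, $\|R\|\le c_0/2$ and $\tr R\ge-c_1\eps$. A quiet truncation must have boundary close to its mean.

\begin{proposition}\label{prop:wall}
If $X$ is in standard form, has mass $\alpha\in(0,1-\eps]$, and is $\eps$-quiet, then
\[
r\le\frac{C\log(1/\alpha)}{\alpha^2U(\alpha)} .
\]
Consequently $\alpha\le\alpha_0$ for an absolute constant $\alpha_0<1$.
\end{proposition}

\begin{proof}
We first show that $\beta a\le C\log(1/\alpha)$. By Lemma~\ref{lem:basic}, $\tr R\ge-a/2$. So sufficiently good regular approximations of $X$ satisfy \eqref{eq:quiet}, and it is enough to prove the inequality for them.

Let $\gamma'$ be the underlying Gaussian. Since $X$ and $\gamma$ have the same first two moments,
\[
\log(1/\alpha)=\KL(X\|\gamma')=\KL(X\|\gamma)+\KL(\gamma\|\gamma')\ge\KL(X\|\gamma).
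\]
The entropy--MMSE identity \cite{GSV05} states that $\KL(X\|\gamma)=\frac12\int_0^\infty\calE(t)\,dt$. As $J$ is increasing, the right side is at least $J(T)/(2+2T)$. Proposition~\ref{prop:denoise} now gives $\beta a\le C\log(1/\alpha)$.

The bound on $r$ follows from $a\ge r\sqrt\beta\,U(\alpha)/\alpha$ and $\beta\ge\alpha^2/2$. This bound tends to $0$ as $\alpha\to1$, whereas $r\ge c$.
\end{proof}

We next show how to test for quietness. Given four whitened samples $X_1,\dots,X_4$, let $Y=(X_1-X_2)/\sqrt2$ and $Y'=(X_3-X_4)/\sqrt2$, and put
\begin{align*}
\mathbf v&=\tfrac12(|Y|^2-|Y'|^2)(X_1+X_2-X_3-X_4),\\
\mathbf R&=(|Y|^2-|Y'|^2)(YY^T-Y'Y'^T)-2(Y\cdot Y')(YY'^T+Y'Y^T).
\end{align*}

\begin{center}\fbox{\parbox{0.92\textwidth}{
\textbf{Algorithm 2:} \textsc{Kurtosis-Test}$(\calD,\eps,\alpha)$
\begin{enumerate}
\item Whiten to accuracy $\eta=c_\alpha\eps$, and let $N=C_\alpha n^2/\eps^2$.
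\item Let $\wh v$ be an average of $N$ independent copies of $\mathbf v$. Let $\wh R_1,\wh R_2$ be two independent averages of $N$ copies of $\mathbf R$.
\item Output ``truncated'' if $|\wh v|>c_0/8$, or $\langle\wh R_1,\wh R_2\rangle>(c_0/8)^2$, or $\tr\wh R_1<-c_1\eps/2$. Otherwise output ``un-truncated.''
\end{enumerate}}}\end{center}

\begin{lemma}\label{lem:kurt}
\textsc{Kurtosis-Test} runs in time $O_\alpha(n^4/\eps^2)$. With probability at least $0.98$, it outputs ``un-truncated'' on a Gaussian, and ``truncated'' on a convex truncation of mass at least $\alpha$ whose standard form is not $\eps$-quiet.
\end{lemma}

\begin{proof}
The running time is immediate. Condition on \eqref{eq:white}. In both cases, Fact~\ref{fact:BL} and Lemma~\ref{lem:basic} show that $X$ and $\wt X$ satisfy a Poincar\'e inequality with constant $O(\alpha^{-2})$. So does a tuple of independent copies.

For symmetric $Q,Q'$, write the third and fourth cumulants of $X$ as
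\[
\kappa_3(Q,\theta)=\Cov(X^TQX,\theta\cdot X),\qquad
\kappa_4(Q,Q')=\Cov(X^TQX,X^TQ'X)-2\langle Q,Q'\rangle .
\]
By the Poincar\'e inequality these bilinear forms have norm at most $C_\alpha$. We have $v=\kappa_3(I,\cdot)$ and $R=\kappa_4(I,\cdot)$. The same contractions of the cumulants of $\wt X$ are
\[
\wt v=S\,\kappa_3(S^2,\cdot),\qquad \wt R=S\,\kappa_4(S^2,\cdot)\,S .
\]
Both vanish for a Gaussian. In general, $\|S^2-I\|\le\eta$ and $\tr\wt R=\kappa_4(S^2,S^2)$ give
\[
|\wt v|\ge(1-\eta)|v|-C_\alpha\eta,\quad
\|\wt R\|\ge(1-\eta)\|R\|-C_\alpha\eta,\quad
\tr\wt R\le\tr R+2\eta\|R\|+C_\alpha\eta^2 .
\]
So if $X$ is not quiet and $c_\alpha$ is small, then $|\wt v|\ge c_0/4$, or $\|\wt R\|\ge c_0/4$, or $\tr\wt R\le-3c_1\eps/4$.

The estimators are unbiased. We have $\E[|Y|^2(X_1+X_2-2m)]=\wt v$, so $\E[\mathbf v]=\wt v$. The vector $Y$ has covariance $S^2$, and its fourth cumulant is half that of $\wt X$. So the two terms of $\mathbf R$ have means $\wt R+4S^4$ and $-4S^4$.

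The centered quadratics $|Y|^2-|Y'|^2$ and $Y\cdot Y'$ have $L^4$ norm $O_\alpha(\sqrt n)$, by the Poincar\'e inequality and Fact~\ref{fact:holder}. In the same way, $Y^TQY-Y'^TQY'$ and $Y^TQY'$ have $L^4$ norm $O_\alpha(\|Q\|)$. Hence
\[
\E\langle\mathbf R,Q\rangle^2\le C_\alpha n\|Q\|^2,\qquad \E(\mathbf v\cdot\theta)^2\le C_\alpha n|\theta|^2 .
\]
It follows that $\E|\wh v-\wt v|^2$ and $\Var[\tr\wh R_1]$ are $O_\alpha(n^2/N)$. Also $\langle\wh R_1,\wh R_2\rangle$ has mean $\|\wt R\|^2$ and variance $O_\alpha(\|\wt R\|^2n/N+n^4/N^2)$. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:mass}}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
If $\alpha>\alpha_0$, then by Proposition~\ref{prop:wall} no truncation with mass in $[\alpha,1-\eps]$ is quiet. So \textsc{Kurtosis-Test}$(\calD,\eps,\alpha_0)$ is the required tester.

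For general $\alpha$, let $r_\alpha<\infty$ be the supremum of the bound in Proposition~\ref{prop:wall} over masses in $[\alpha,1)$. Run \textsc{Kurtosis-Test}$(\calD,\eps,\alpha)$, and then draw $C_\alpha n$ further whitened samples. Output ``truncated'' if that test did, or if the convex hull of the new samples does not contain the ball of radius $2r_\alpha+2$ about the origin.

Lemma~\ref{lem:kurt} handles truncations that are not quiet. For a quiet truncation, \eqref{eq:white} shows that the support of $\wt X$ has a boundary point of norm at most $2r_\alpha+1$. So the hull cannot contain the ball.

For a Gaussian, every halfspace $\{x:\theta\cdot x>2r_\alpha+2\}$ with $|\theta|=1$ has probability at least $c_\alpha$ under $\wt X$. Halfspaces have VC dimension $n+1$. By the $\eps$-net theorem \cite{HW87}, with probability $0.99$ each of these halfspaces contains a sample. In that case the hull contains the ball.
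\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run \textsc{Kurtosis-Test}$(\calD,\eps,\alpha_0)$ and \textsc{Moment-Test}$(\calD,1-\alpha_0)$, and output ``truncated'' if either does. A Gaussian passes both tests with probability at least $0.96$. The first test detects every truncation with mass in $(\alpha_0,1-\eps]$. The second detects every truncation with mass at most $\alpha_0$, and it costs $n^{O(1)}$.
\end{proof}

\section{Lower Bound for Testing with Unknown Variance}

In this section we prove Theorem~\ref{thm:lb}. We write $\vol(K)=\gamma(K)$, and we let $\varphi_n$ denote the density of $\gamma$. All $o(1)$ terms are uniform over the stated range of $\eps$.

\subsection{Useful Preliminaries}

Let $L=\log(n/\eps)$ and $M=\lceil(n/\eps)^{10}\rceil$. Draw $g_1,\dots,g_M\sim\gamma$ independently, and let
\[
K=\{x:|g_j\cdot x|\le t\sqrt n\text{ for all }j\}.
\]
Define
\[
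p(y)=2\Phi(-t\sqrt{n/y}),\qquad \xi(y)=-M\log(1-p(y)).
\]
Then $\Pr[x\in K]=e^{-\xi(|x|^2)}$, and the complement of the $j$th slab has volume $p(|g_j|^2)$. Choose $t$ so that $\xi(n)=2\eps$. This gives $t^2=\Theta(L)$.

Let $\mathcal W=[n-n^{2/3},n+n^{2/3}]$. For $x\sim\gamma$, the probability that $|x|^2\notin\mathcal W$ is at most $e^{-cn^{1/3}}$. This is smaller than any fixed power of $\eps/n$. For $y\in\mathcal W$ we have $t^2n/y=t^2+o(1)$, so the standard Gaussian tail estimates give
\begin{equation}\label{eq:xi}
p(y)=(2+o(1))\frac\eps M,\quad \xi(y)=(2+o(1))\eps,\quad 0\le\xi'(y)\le\frac{C\eps L}n,\quad|\xi''(y)|\le\frac{C\eps L^2}{n^2}.
\end{equation}
In particular, $\bar\alpha=\E[\vol(K)]$ lies in $[1-2.1\eps,1-1.7\eps]$.

\begin{lemma}\label{lem:conc}
We have $\Var[\vol(K)]\le C/M$. For $0\le\lambda\le2n^2/\eps^2$, we have $\E[\vol(K)^\lambda]\le(1+o(1))\bar\alpha^\lambda$.
\end{lemma}

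\begin{proof}
Reveal the $g_j$ in order. The $j$th increment of the Doob martingale of $\vol(K)$ is $\E[\ell_j\mid g_1,\dots,g_{j-1}]-\ell_j$. Here $\ell_j$ is the expected volume removed by slab $j$ and by no other slab, given $g_1,\dots,g_j$. We have $0\le\ell_j\le p(|g_j|^2)$, and $\E[p(|g_j|^2)^2]\le C/M^2$ by \eqref{eq:xi}. This proves the variance bound.

Since $e^{-z}\le1-z+z^2/2$ for $z\ge0$, it also gives $\E e^{\lambda(\vol(K)-\bar\alpha)}\le e^{C\lambda^2/M}$ for all $\lambda\ge0$. Now use $(z/\bar\alpha)^\lambda\le e^{\lambda(z-\bar\alpha)/\bar\alpha}$.
\end{proof}

Let $w(x)=\varphi_n(x)e^{-\xi(|x|^2)}/\bar\alpha$, which is a probability density. Let $q$ be the density of $N(0,s^2I)$, where $s^{-2}=1+2\xi'(n)$.

\begin{lemma}\label{lem:hell}
We have $\int(\sqrt w-\sqrt q)^2\le C\eps^2L^4/n^2$.
\end{lemma}

\begin{proof}
Let $\zeta(y)=\xi(y)-\xi(n)-\xi'(n)(y-n)$. Then $\wt q(x)=w(x)e^{\zeta(|x|^2)}$ is a constant multiple of $q$. By \eqref{eq:xi}, $|\zeta(y)|\le C\eps L^2(y-n)^2/n^2\le1$ on $\mathcal W$. Also $w\le2\varphi_n$ and $\E_\gamma(|x|^2-n)^4\le Cn^2$. So the region $|x|^2\in\mathcal W$ contributes at most $C\eps^2L^4/n^2$ to $\int(\sqrt w-\sqrt{\wt q})^2$.

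Everywhere, $\wt q\le2e^{n\xi'(n)}\varphi_n\le e^{CL}\varphi_n$. So the complementary region contributes at most $e^{CL-cn^{1/3}}$, which is negligible. Finally, $\sqrt w$ and $\sqrt q$ are nonnegative unit vectors in $L^2$. Their distance is therefore at most $\sqrt2$ times the distance from $\sqrt w$ to any multiple of $\sqrt q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Let $N\le cn^2/(\eps^2L^4)$. Reweight the law of $K$ by $\vol(K)^N/\E[\vol(K)^N]$. Draw $K$ from the reweighted law, and then draw $N$ samples from $\gamma|_K$. The joint density of the samples is
\[
\pi(x_1,\dots,x_N)=\frac{\Pr[x_1,\dots,x_N\in K]}{\E[\vol(K)^N]}\prod_{i=1}^N\varphi_n(x_i),
\]
where the probability and the expectation refer to the original law of $K$.

\v{S}id\'ak's inequality \cite{Sid67} states that $\Pr[\max_i|G_i|\le z]\ge\prod_i\Pr[|G_i|\le z]$ for every centered Gaussian vector $(G_i)$. Applying it to each slab gives
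\[
\Pr[x_1,\dots,x_N\in K]\ge\prod_ie^{-\xi(|x_i|^2)} .
\]
By Lemma~\ref{lem:conc}, it follows that $\pi\ge(1-o(1))\,w^{\otimes N}$ pointwise. So $\pi$ and $w^{\otimes N}$ are at total variation distance $o(1)$. By Lemma~\ref{lem:hell} and the subadditivity of squared Hellinger distance, $w^{\otimes N}$ and $q^{\otimes N}$ are at total variation distance at most $0.1$ when $c$ is small.

It remains to check the mass of $K$. Under the original law, $|\vol(K)-\bar\alpha|>\eps/2$ has probability at most $C/(M\eps^2)=o(1)$. By Lemma~\ref{lem:conc} with $\lambda=2N$, the reweighting factor has second moment $1+o(1)$. By Cauchy--Schwarz, this event has probability $o(1)$ under the reweighted law as well. So $\vol(K)\in[1-3\eps,1-\eps]$ with probability $1-o(1)$.

An $N$-sample algorithm with success probability $9/10$ would therefore distinguish $\pi$ from $q^{\otimes N}$ with advantage $0.8-o(1)$. Their total variation distance is at most $0.1+o(1)$, so no such algorithm exists. \qed

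\end{document}
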